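# Formal and biholomorphic equivalence with algebraic models

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Finite type and nondegeneracy
3. Equivalence with an algebraic model – the main results
4. Some applications and examples
5. A convergence criterion
6. Proof of Theorem D
7. Proofs of Theorems A and B
8. Proof of Theorem C

## 1. Introduction

Since the work of Chern and Moser [CM], the local equivalence problem for real-analytic hypersurfaces in $\mathbb C^N$ has usually been attacked in two steps. One decides whether two germs are formally equivalent, and then asks whether a convergent equivalence exists. The second step is understood at points of finite type. It was carried out for finitely nondegenerate hypersurfaces by Baouendi, Ebenfelt and Rothschild [BER2], for algebraic targets by Mir [Mi] (see also [MMZ]), and in general by Baouendi, Mir and Rothschild [BMR].

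At points of infinite type it can fail. Kossovskiy and Shafikov [KS] used differential equations with an irregular singularity to construct hypersurfaces in $\mathbb C^2$ that are formally but not biholomorphically equivalent. The positive results that we know at such points concern special classes in $\mathbb C^2$; see [JL], [EKL] and the survey [LM]. They leave the following problem.

*If a germ of a real-analytic hypersurface is formally equivalent to a real-algebraic one, must the two be biholomorphically equivalent?*

There is a parallel problem for neighborhoods of a compact complex submanifold $A\subset X$. Hirschowitz conjectured that the formal neighborhood determines the germ whenever $A$ is unobstructed and its normal bundle is globally generated ([Hi]; see [Hw1, Conjecture 1.3]). Sufficiently positive normal bundles were treated in [CG] and [Hi]. In the semipositive case, Hwang [Hw1–2] and Hong and Hwang [HH] obtained results for *general* deformations of $A$. Special members of the family are not covered, even when $X$ is projective, and Mok has asked whether convergence can fail for them (see [Hw2, §1]).

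We answer the first problem affirmatively, in every dimension and at every point (Theorem A and Corollary 3.1). Only one of the two germs is assumed algebraic, so the equivalences are in general transcendental. The same method proves Hirschowitz's conjecture, with convergence, for *every* member of a bracket-generating family on a projective manifold (Theorem B). Without the bracket condition the conjecture is false even on projective manifolds (Theorem C).

We use finite nondegeneracy, as does Ebenfelt's paper [E] on Levi degenerate hypersurfaces in $\mathbb C^3$. There, as in [CM], the nonlinear problem is reduced to a linear operator attached to a polynomial model. Finite nondegeneracy takes the place of the Levi form and keeps the kernel of the operator finite dimensional.

We take the whole algebraic germ as the model. It may be arbitrarily degenerate at the base point, so we study the kernel at nearby generic points, where finite nondegeneracy is available. The kernel consists of algebraic functions. The linearized equation therefore has no irregular singularity at the base point, and this forces the formal solution of the nonlinear equation to converge.

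## 2. Finite type and nondegeneracy

An *incidence germ* is a germ at $0$ of a complex submanifold $\mathcal M\subset\mathbb C^N_x\times\mathbb C^{N'}_y$, of codimension $d\ge1$, on which both projections are submersions. After renumbering the coordinates we may write $x=(z,w)$ and $y=(\chi,\tau)$, with $w,\tau\in\mathbb C^d$, and define $\mathcal M$ by either of the equations
$$
w=Q(z,y)=\sum_\alpha Q_\alpha(y)z^\alpha,\qquad \tau=P(\chi,x)=\sum_\beta P_\beta(x)\chi^\beta. \tag{2.1}
$$
A holomorphic function is *Nash* if it is algebraic over the rational functions. We call $\mathcal M$ Nash if $P$ and $Q$ are.

Let $\mathcal L_x$ and $\mathcal L_y$ consist of the vector fields on $\mathcal M$ that annihilate $x$ and $y$, respectively. We say that $\mathcal M$ is of *finite type* at a point if these fields and their iterated brackets span the tangent space there. It is *generically of finite type* if this holds off a proper analytic subset. By the Frobenius theorem, the latter property fails exactly when, near a generic point, some nonconstant function on $\mathcal M$ is both a function of $x$ and a function of $y$.

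We call $\mathcal M$ *nondegenerate* if no nonzero germ of a vector field $\sum a_j(x)\partial/\partial x_j$ is tangent to it. Incidence germs arise for us in two ways.

(a) The complexification of a real-analytic generic submanifold $M\subset\mathbb C^N$ is an incidence germ with $P=\bar Q$. It is Nash when $M$ is real-algebraic. Finite type has its usual meaning, and nondegeneracy is holomorphic nondegeneracy. If $M$ is connected and of finite type at one point, then its complexification at any point is generically of finite type.

(b) Let $A$ be a connected compact submanifold of a complex manifold $X$, with $0<\dim A<\dim X$. We call $A$ *free* if its normal bundle is globally generated and the Douady space [D] of $X$ is smooth at $[A]$. Over a small connected neighborhood $K$ of $[A]$, the universal family $U\subset X\times K$ is then an incidence germ at each of its points. The deformations of $A$ are *bracket-generating* if $U$ is of finite type at some point; compare [HH, Definition 1.6]. That point need not lie over $[A]$.

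For comparison, we recall the two closest earlier results. Neither is used below.

**Theorem 2.2 ([BMR]).** *A formal equivalence between real-analytic generic submanifolds, at points of finite type, can be approximated to any order by holomorphic equivalences. It converges if the submanifolds are holomorphically nondegenerate.*

**Theorem 2.3 ([HH, Theorem 1.8]).** *Let the family in* (b) *be bracket-generating. Suppose that the two maps from $U$ to Grassmann bundles of $TK$ and $TX$, given by the tangent spaces of the two fibrations, are generically immersive. Then, for the members in a nonempty Zariski-open subset of $K$, every isomorphism of the formal neighborhood with another one converges.*

We shall use three standard facts.

**(F1)** Nash functions are algebraically dependent if and only if their differentials are everywhere linearly dependent.

**(F2)** Composition with a formal map whose generic rank equals the dimension of its target is injective on formal power series.

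**(F3)** A formal solution, without constant term, of a system of analytic equations can be approximated to any order by convergent solutions (Artin [A]). In particular, a formal power series that is a root of a nonzero polynomial with convergent coefficients converges.

## 3. Equivalence with an algebraic model – the main results

**Theorem A.** *Let $M\subset\mathbb C^N$ be a connected real-algebraic generic submanifold that is of finite type at some point, and let $p\in M$ be arbitrary. Let $(\tilde M,\tilde p)$ be a real-analytic generic germ of the same dimension in $\mathbb C^N$. Let $H$ be a formal map sending $(\tilde M,\tilde p)$ into $(M,p)$, with $\operatorname{Jac}H\not\equiv0$.*

(i) *For every $\ell$ there is a holomorphic map sending $(\tilde M,\tilde p)$ into $(M,p)$ that agrees with $H$ to order $\ell$.*

(ii) *If $M$ is holomorphically nondegenerate, then $H$ converges.*

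A hypersurface that is nowhere of finite type is Levi-flat. Levi-flatness is a formal invariant, and real-analytic Levi-flat germs are biholomorphic to a real hyperplane. We therefore obtain the following.

**Corollary 3.1.** *A germ of a real-analytic hypersurface in $\mathbb C^N$ that is formally equivalent to a germ of a real-algebraic hypersurface is biholomorphically equivalent to it.*

*Remark.* Holomorphic nondegeneracy is needed in (ii). So is the hypothesis on the type, since a product $M_0\times\mathbb R$ has divergent automorphisms. We make no claim about submanifolds of higher codimension that are nowhere of finite type.

We write $\hat X_A$ for the formal neighborhood of $A$ in $X$.

**Theorem B.** *Let $A$ be a free submanifold of a projective manifold $X$ whose deformations are bracket-generating. Let $\tilde A$ be a compact submanifold of any complex manifold $\tilde X$. Then every isomorphism from the formal neighborhood of $\tilde A$ to $\hat X_A$ is induced by a biholomorphism of neighborhoods.*

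**Theorem C.** *There are a rational projective manifold $X$ and a smooth rational curve $A\subset X$, with normal bundle $\mathcal O(1)^6\oplus\mathcal O^{19}$, such that some embedding $\tilde A\subset\tilde X$ in a complex manifold is formally isomorphic to $A\subset X$ but not biholomorphic to it as a germ.*

The curve in Theorem C is free, since its normal bundle has no first cohomology. We do not assert that $\tilde X$ is projective.

Theorems A and B rest on one local statement.

**Theorem D.** *Let $\tilde{\mathcal M},\mathcal M\subset\mathbb C^N\times\mathbb C^{N'}$ be incidence germs of the same codimension. Assume that $\mathcal M$, given by (2.1), is Nash and generically of finite type. Let $f(x)$ and $g(y)$ be formal maps without constant terms, with $\operatorname{Jac}f\not\equiv0$ and $\operatorname{Jac}g\not\equiv0$, such that $(f,g)$ sends $\tilde{\mathcal M}$ into $\mathcal M$. Then every $P_\beta\circ f$ converges. If $\mathcal M$ is nondegenerate, then $f$ converges.*

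## 4. Some applications and examples

### 4.1. Hypersurfaces of infinite type

For $m\ge1$, the hypersurface
$$
\operatorname{Im}w=(\operatorname{Re}w)^m\left(|z_1|^2+z_1^2\bar z_2+\bar z_1^2z_2\right)
$$
is of infinite type at $0$. At its points with $z=0$ and $w\ne0$ it is 2-nondegenerate, of type (A.i.2) in [E]. It is therefore holomorphically nondegenerate, and every formal transformation of a real-analytic germ to this model converges.

Corollary 3.1 also gives an obstruction to algebraicity. If two real-analytic hypersurface germs are formally but not biholomorphically equivalent, as in [KS], then neither is even formally equivalent to an algebraic one.

### 4.2. Rational curves

The families of Goursat type in [Hw2] are bracket-generating. Hence the example asked for by Mok does not exist on a projective manifold.

The free lines on a smooth hypersurface of degree less than $n$ in $\mathbb P^{n+1}$, $n\ge4$, form a bracket-generating family [HH]. Convergence for a general line is [HH, Corollary 1.9]. Theorem B gives it for every free line.

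Points of infinite type do occur here. Let $X$ be a smooth cubic fourfold containing a plane $\Pi$. The bundle $N_{\Pi/X}$ is the kernel of a map $\mathcal O(1)^3\to\mathcal O(3)$ given by three conics without a common zero. These restrict to a basis of $H^0(\mathcal O(2))$ on a general line $A\subset\Pi$, so $N_{A/X}=\mathcal O(1)\oplus\mathcal O^2$.

The lines near $A$ through a point of $\Pi$ thus form a single smooth curve, which must be the pencil in $\Pi$. The threefold of pointed lines in $\Pi$ is therefore tangent to both fibrations of the fivefold $U$, and $U$ is of infinite type along it.

## 5. A convergence criterion

### 5.1. Isotrivial linear systems

Let $k$ be a field of characteristic zero with commuting derivations $\partial_1,\dots,\partial_n$. Consider a system of linear differential equations over $k$ in unknowns $\eta_1,\dots,\eta_m$. Its *module* is the $k$-vector space on the symbols $\partial^\alpha\eta_j$, divided by the equations and all their derivatives. The $\partial_i$ act on it by the Leibniz rule.

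We call the system *isotrivial* if its module is finite dimensional and, after extension of scalars to the algebraic closure of $k$, is spanned by elements killed by all $\partial_i$. This property passes to quotient modules.

Let $t=(t_1,\dots,t_n)$, and let $F\subset\hat F$ be the fraction fields of $\mathbb C\{t\}\subset\mathbb C[[t]]$.

**Proposition 5.1.1.** *Let $u\in\mathbb C[[t]]^m$ solve a system of differential equations that are polynomial in the unknowns and their derivatives, with coefficients in $\mathbb C\{t\}$. If the linearization of the system along $u$ is isotrivial over $\hat F$, then $u$ converges.*

*Remark.* Finite dimensionality alone is not enough. Euler's equation $t^2u'=u-t$ has a divergent solution, and its linearization is solved by $e^{-1/t}$.

### 5.2. One variable

The next lemma is a version for systems of Malgrange's criterion [Ma]. We write $\delta=s\,d/ds$.

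**Lemma 5.2.1.** *Let $R(s,Y)$ be a vector of quotients of elements of $\mathbb C\{s\}[Y]$, with common denominator $g$. Let $y\in\mathbb C[[s]]^m$ satisfy $g(s,y)\ne0$ and $\delta y=R(s,y)$. Suppose that for some $\Theta\in GL_m(\mathbb C((s)))$ the matrix*
$$
B=\Theta^{-1}\left(R_Y(s,y)\Theta-\delta\Theta\right)
$$
*has entries in $\mathbb C[[s]]$. Then $y$ converges.*

*Proof.* Choose an integer $\kappa>\operatorname{ord}g(s,y)$ such that $s^\kappa\Theta$ and $s^\kappa\Theta^{-1}$ have no poles. Fix an integer $\nu>\max(6\kappa,\|B(0)\|)$. Let $y_l$ and $\Theta_l$ be obtained by dropping the terms of degree at least $l$.

For large $l$, the matrices $s^\kappa\Theta_l^{\pm1}$ are holomorphic. Moreover, $g(s,y_l+s^\kappa v)$ is congruent to $g(s,y)$ modulo $s^\kappa$, so it divides $s^\kappa$ in $\mathbb C\{s,v\}$. Hence
$$
R(s,y_l+s^\kappa v)=R(s,y_l)+s^\kappa R_Y(s,y_l)v+s^{-\kappa}S(s,v),
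$$
where $S$ is holomorphic and vanishes to second order in $v$.

Put $y=y_l+s^\nu\Theta_l\eta$. Then $\eta\in s\,\mathbb C[[s]]^m$ for large $l$. Substituting $v=s^{\nu-2\kappa}(s^\kappa\Theta_l)\eta$ gives
$$
\delta\eta+\nu\eta=e_l+B_l\eta+s^{\nu-6\kappa}S_1(s,\eta),
$$
where $S_1$ is holomorphic and
$$
e_l=s^{-\nu}\Theta_l^{-1}\big(R(s,y_l)-\delta y_l\big),\qquad B_l=\Theta_l^{-1}\big(R_Y(s,y_l)\Theta_l-\delta\Theta_l\big).
$$
These are convergent Laurent series, and they tend $s$-adically to $0$ and $B$ as $l\to\infty$. For large $l$ we therefore have
$$
\delta\eta+C\eta=s\,h(s,\eta),\qquad C=\nu I-B(0), \tag{5.2.2}
$$
with $h$ holomorphic.

The matrices $C+jI$, $j\ge0$, are invertible, so (5.2.2) has only one formal solution without constant term. Since $\|\lambda^C\|\le1$ for $0<\lambda\le1$, the map
$$
\eta\mapsto s\int_0^1\lambda^C\,h\big(\lambda s,\eta(\lambda s)\big)\,d\lambda
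$$
is a contraction on a small ball of bounded holomorphic functions on a small disc. Its fixed point is that solution. ∎

### 5.3. Proof of Proposition 5.1.1

Let $E\subset\hat F$ be the field generated over $F$ by all derivatives of $u$, and let $\Omega=\Omega_{E/F}$ be its space of Kähler differentials. Since $\partial_i$ preserves $E$ and $F$, it acts on $\hat F\otimes_E\Omega$ by
$$
\partial_i(a\,db)=\partial_ia\,db+a\,d(\partial_ib);
$$
see [J]. The assignment $\partial^\alpha\eta_j\mapsto d(\partial^\alpha u_j)$ commutes with the $\partial_i$ and maps the module of the linearized system onto $\hat F\otimes_E\Omega$. Thus $E$ has finite transcendence degree $r=\dim_E\Omega$ over $F$. Moreover, over a finite extension $\hat F_1$ of $\hat F$, the space $\hat F_1\otimes_E\Omega$ has a basis $\omega_1,\dots,\omega_r$ killed by all $\partial_i$.

*Step 1: a closed system.* Let $E_j$ be generated over $F$ by the derivatives of order at most $j$. For large $j$, the field $E$ is algebraic over $E_j$. Since $\partial_iE_j\subset E_{j+1}$, differentiating minimal polynomials shows that $E_{j+1}$ is stable under the $\partial_i$. Hence $E=E_{j+1}$.

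By the primitive element theorem, $E=F(y_0,\dots,y_r)$, where all $y_j$ lie in $\mathbb C[[t]]$ and $y_1,\dots,y_r$ is a transcendence basis. It suffices to prove that $y$ converges, for then $u\in F^m$ and (F3) applies.

Choose $G\in\mathbb C\{t\}[Y_0,\dots,Y_r]$ with $G(t,y)=0$ and $G_{Y_0}(t,y)\ne0$. Let $\delta=\sum t_i\partial_i$. For $j\ge1$ write $\delta y_j=R_j(t,y)$, where $R_j\in F(Y)$ has a denominator that does not vanish at $y$. Define $R_0\in F(Y)$ by the identity
$$
G^\delta+\sum_{j=0}^rG_{Y_j}R_j\equiv0, \tag{5.3.1}
$$
where $G^\delta$ is obtained by applying $\delta$ to the coefficients of $G$. Then $\delta y=R(t,y)$.

*Step 2: its linearization.* Write $R_Y=R_Y(t,y)$ and $\lambda=G_Y(t,y)$. Differentiating (5.3.1) in $Y$ gives $\delta\lambda+\lambda R_Y=0$.

In $\Omega$ we have $\delta(dy)=R_Y\,dy$ and $\lambda\,dy=0$. Writing $dy=\sum_j\theta^j\omega_j$, we obtain $r$ independent columns $\theta^j\in\hat F_1^{\,r+1}$ that span $\ker\lambda$ and satisfy $\delta\theta^j=R_Y\theta^j$.

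Choose a further column $\theta$ with $\lambda\theta=1$. Then $\lambda(R_Y\theta-\delta\theta)=-\delta(\lambda\theta)=0$. Thus $\Theta_0=(\theta^1,\dots,\theta^r,\theta)$ is invertible and
$$
\Theta_0^{-1}(R_Y\Theta_0-\delta\Theta_0)=\begin{pmatrix}0&b\\0&0\end{pmatrix},\qquad b\in\hat F_1^{\,r}. \tag{5.3.2}
$$

*Step 3: restriction to lines.* Write $\hat F_1=\hat F(\vartheta)$. Choose a nonzero $h\in\mathbb C[[t]]$ with the following properties:

- the minimal polynomial of $\vartheta$ has coefficients in $\mathbb C[[t]][1/h]$, and its discriminant is a unit there;
- the denominator of $R$, evaluated at $y$, is a unit there;
- the entries of $\Theta_0^{\pm1}$ and $b$ lie in $\mathbb C[[t]][1/h][\vartheta]$.

Let $c\in\mathbb C^n$ be a point at which the lowest homogeneous part of $h$ is nonzero. The substitution $t=cs$ maps $\mathbb C[[t]][1/h]$ to $\mathbb C((s))$ and takes $\delta$ to $s\,d/ds$. By Puiseux's theorem it extends to $\vartheta$, with values in some $\mathbb C((s^{1/e}))$. The extension still respects the derivations, because the image of $\vartheta$ is a simple root.

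Hence (5.3.2) specializes to the line. Replace $s$ by $s^e$, which multiplies $R$ by $e$, and multiply the last column of $\Theta_0$ by a high power of $s$. The resulting matrix satisfies the hypothesis of Lemma 5.2.1. Thus $y(cs)$ converges for every $c$ in a nonempty open set.

By Baire's theorem, there are a ball and a constant $C$ such that the homogeneous part of $y$ of degree $j$ is bounded by $C^{j+1}$ on that ball, for all $j$. A polynomial of degree $j$ that is bounded by $1$ on this ball is bounded by $C_1^j$ on the unit ball, with $C_1$ independent of $j$. Hence $y$ converges. ∎

## 6. Proof of Theorem D

### 6.1. The setup

Fix a small connected representative of $\mathcal M$, with $P$ and $Q$ holomorphic on polydiscs. Among the components of the $P_\beta$, choose a maximal algebraically independent set $p=(p_1,\dots,p_a)$. Choose $q=(q_1,\dots,q_b)$ in the same way from the $Q_\alpha$.

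Let $W\subset\mathbb C^a_u\times\mathbb C^b_v$ be the Zariski closure of $(p,q)(\mathcal M)$. It is irreducible. Let $\Phi(u,v)$ be a column of polynomials generating its ideal.

By (F1), the maps $p$ and $q$ are submersions at generic points. There $P$ depends on $x$ only through $p(x)$, and $Q$ depends on $y$ only through $q(y)$. Thus $\mathcal M$ is locally the inverse image under $(p,q)$ of a submanifold of codimension $d$. By (F1) again, $W$ has codimension $d$.

Call a point of $\mathcal M$ *good* if $p$ and $q$ are submersions there, its image is a smooth point of $W$, and $\mathcal M$ is of finite type there. All points off a proper analytic subset are good. Near a good point,
$$
T\mathcal M=\ker d\big(\Phi(p(x),q(y))\big). \tag{6.1.1}
$$

The role of the linear operator in [E, §9] is played by the following system on $\mathcal M$, with unknowns $\eta\in\mathbb C^a$ and $\zeta\in\mathbb C^b$:
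$$
\Phi_u(p,q)\,\eta+\Phi_v(p,q)\,\zeta=0,\qquad \mathcal L_x\eta=0,\qquad \mathcal L_y\zeta=0. \tag{6.1.2}
$$
We use the coordinates $t=(x,\chi)$ on $\mathcal M$ and Nash bases of $\mathcal L_x$ and $\mathcal L_y$. The coefficients of (6.1.2) then generate a finite extension $k$ of $\mathbb C(t)$.

### 6.2. The kernel at a good point

The following is a linear form of the Segre set argument of [BER1].

**Lemma 6.2.1.** *At a good point $m_0=(x_0,y_0)$, the formal solutions of (6.1.2) form a finite dimensional space, and all of them are algebraic over $\mathbb C(t)$.*

*Proof.* Let $L_j=\partial/\partial\chi_j$ be the coordinate basis of $\mathcal L_x$. We first check finite nondegeneracy: *the rows of the matrices $L^\alpha\big(\Phi_u(p,q)\big)(m_0)$ span $\mathbb C^a$.*

Suppose that all these rows annihilate $\xi$, and write $\xi=dp(x_0)\xi'$. Then $\Phi_u(p,q)\xi$ vanishes along the fiber $\{x=x_0\}$ of $\mathcal M$ near $m_0$. By (6.1.1), the vector $(\xi',0)$ is tangent to $\mathcal M$ along that fiber. Thus $P_x(\chi,x_0)\xi'=0$ for an open set of $\chi$, and hence for all $\chi$. It follows that $dP_\beta(x_0)\xi'=0$ for all $\beta$, so $\xi=0$.

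In a formal solution, $\eta$ is a series in $x-x_0$ and $\zeta$ is a series in $y-y_0$. Apply the $L^\alpha$ to the first equation of (6.1.2) and solve for $\eta$ by Cramer's rule. Then differentiate along Nash lifts of the $\partial/\partial x_i$. The same can be done with the roles of $x$ and $y$ reversed. For some $r$ and all $\beta$ we obtain
$$
\partial_x^\beta\eta=\sum_{|\alpha|\le|\beta|+r}A_{\beta\alpha}\,\partial_y^\alpha\zeta,\qquad
\partial_y^\beta\zeta=\sum_{|\alpha|\le|\beta|+r}B_{\beta\alpha}\,\partial_x^\alpha\eta. \tag{6.2.2}
$$
The coefficients are Nash near $m_0$ and do not depend on the solution.

For $m\in\mathcal M$, let $\Gamma_1(m,s)$ be the point of $\mathcal M$ with the same $x$ and with $\chi$ increased by $s$. Let $\Gamma_2(m,s)$ be the point with the same $y$ and with $z$ increased by $s$. Define Nash maps by $\gamma_0=m_0$ and
$$
\gamma_{j+1}(s^1,\dots,s^{j+1})=\Gamma_i\big(\gamma_j(s^1,\dots,s^j),s^{j+1}\big),
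$$
where $i$ alternates between $1$ and $2$.

Choose $j$ such that $\gamma_j$ has the largest generic rank, and a small $s$ at which this rank is attained. By the rank theorem, $\gamma_j$ near $s$ and $\gamma_{j+2}$ near $(s,0,0)$ have the same image, a submanifold $S$. Both $\mathcal L_x$ and $\mathcal L_y$ are therefore tangent to $S$. By finite type, $S$ is open. Hence $\gamma_j$ has generic rank $\dim\mathcal M$.

Each step from $\gamma_i$ to $\gamma_{i+1}$ leaves unchanged either the derivatives of $\eta$ or those of $\zeta$. The others are then given by (6.2.2). By induction,
$$
(\eta,\zeta)\circ\gamma_j=C(s)\,J,
$$
where $C$ is a Nash matrix independent of the solution and $J$ is the jet of order $jr$ of $(\eta,\zeta)$ at $m_0$. By (F2), this jet determines the solution.

Finally, let $\varphi$ be a component of a solution. The Nash functions $t\circ\gamma_j$ and $\varphi\circ\gamma_j$ have dependent differentials. By (F1) they satisfy a nontrivial polynomial relation, and by (F2) so do $t$ and $\varphi$. ∎

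**Lemma 6.2.3.** *The system (6.1.2) is isotrivial over $k$.*

*Proof.* Choose a basis $\mathcal B$ of its module among the derivatives of the unknowns. The coordinates of all derivatives in this basis form a countable set of meromorphic functions on $\mathcal M$. Choose a good point $t_0$ at which all of them are holomorphic.

Let $\mathcal R\subset k$ be the ring of elements holomorphic at $t_0$. The $\mathcal R$-span of $\mathcal B$ contains the unknowns and is stable under differentiation. For $e$ in this span and $b\in\mathcal B$, let $\ell_b(e)$ be the $b$-coordinate of $e$, evaluated at $t_0$. Set
$$
T_b(e)=\sum_\alpha\ell_b(\partial^\alpha e)\frac{(t-t_0)^\alpha}{\alpha!}.
$$
This map is $\mathcal R$-linear and commutes with differentiation. It therefore takes the unknowns to a formal solution. These solutions are independent, since $T_b(b')(t_0)$ is $1$ for $b=b'$ and $0$ otherwise.

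By Lemma 6.2.1, the set $\mathcal B$ is finite and the invertible matrix $\Theta=\big(T_b(b')\big)_{b',b}$ is algebraic over $k$. Regard $\mathcal B$ as a column and write $\partial_i\mathcal B=A_i\mathcal B$. Then $\partial_i\Theta=A_i\Theta$, so the basis $\Theta^{-1}\mathcal B$ is killed by all $\partial_i$. ∎

### 6.3. Conclusion of the proof

Let $\hat F$ be the fraction field of the ring of formal power series on $\tilde{\mathcal M}$ at $0$. The series $u=p\circ f$ and $v=q\circ g$ on $\tilde{\mathcal M}$ satisfy
$$
\Phi(u,v)=0,\qquad\tilde{\mathcal L}_xu=0,\qquad\tilde{\mathcal L}_yv=0. \tag{6.3.1}
$$
This is a system of the kind considered in Proposition 5.1.1.

The product $\operatorname{Jac}f(x)\operatorname{Jac}g(y)$ does not vanish identically on $\tilde{\mathcal M}$. Hence the induced formal map $\phi:\tilde{\mathcal M}\to\mathcal M$ has full generic rank, and composition with $\phi$ embeds $k$ in $\hat F$.

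Over $\hat F$ we may use the derivations dual to the differentials of the components of $t\circ\phi$. They commute, extend the $\partial/\partial t_i$ of $k$, and have the same $\hat F$-span as the coordinate derivations on $\tilde{\mathcal M}$. Under this identification, $\tilde{\mathcal L}_x$ and $\mathcal L_x$ have the same $\hat F$-span, namely the annihilator of $f(x)$. The same holds with $y$ in place of $x$.

The module of the linearization of (6.3.1) is therefore obtained from that of (6.1.2) by extending scalars from $k$ to $\hat F$. It is isotrivial by Lemma 6.2.3. By Proposition 5.1.1, $u$ converges on $\tilde{\mathcal M}$, and hence as a series in $x$.

Each component of $P_\beta$ is algebraic over $\mathbb C(p)$. By (F2), its composition with $f$ is algebraic over $\mathbb C(u)$, so it converges by (F3).

If $a<N$, then Cramer's rule gives a nonzero holomorphic vector field in $x$ that annihilates $p$. It annihilates every $P_\beta$, and so is tangent to $\mathcal M$. Thus $a=N$ when $\mathcal M$ is nondegenerate. In that case each $x_i$ is algebraic over $\mathbb C(p)$, and the preceding argument shows that $f$ converges. ∎

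## 7. Proofs of Theorems A and B

### 7.1. Proof of Theorem A

Move both base points to $0$ and apply Theorem D to the complexifications, with $(f,g)=(H,\bar H)$. This gives (ii).

For (i) we argue as in [BMR]. The equations
$$
P_\beta(Z)=P_\beta(H(x))
$$
are analytic in $(x,Z)$, and finitely many of them generate the ideal of all. By (F3) they have a convergent solution $Z=H_\ell(x)$ that agrees with $H$ to order $\ell$. Thus $P(\chi,H_\ell)=P(\chi,H)$ and, by conjugation, $Q(z,\bar H_\ell)=Q(z,\bar H)$.

The second equation of (2.1) shows that $(H_\ell,\bar H)$ sends $\tilde{\mathcal M}$ into $\mathcal M$. The first equation then shows that $(H_\ell,\bar H_\ell)$ does too. Hence $H_\ell$ sends $\tilde M$ into $M$. ∎

### 7.2. Proof of Theorem B

Let $\psi$ be the formal isomorphism. It suffices to prove that its Taylor series converges at every point of $\tilde A$. By the identity theorem, the sums then induce $\psi$ and patch together. The resulting map is locally biholomorphic and injective on the compact set $\tilde A$, hence biholomorphic near it.

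As in [Hw1], we transfer the family by means of $\psi$. A deformation of a submanifold over an Artinian base lies in a finite infinitesimal neighborhood of that submanifold. Hence $\psi$ induces an isomorphism $g$ between the completed Douady germs $\tilde K$ and $K$, compatible with the universal families $\tilde U$ and $U$. In particular $\tilde A$ is free. Since $X$ is projective, $K$ and $U$ may be taken algebraic.

*The case $\dim A=1$.* The germs of $U$ are Nash and generically of finite type. They are also nondegenerate. Indeed, if a nonzero vector field on $X$ were tangent to all the curves, its local first integrals would contradict bracket generation. Theorem D, applied to $(\psi,g)$ at each point of $\tilde A$, gives the result.

*The case $\dim A\ge2$.* Now $U$ may be degenerate, so we pass to a family of divisors. Fix $a\in A$. Take a line bundle $L$ on $X$ that is very ample and has no higher cohomology on $A$. Take a smooth divisor $D$ through $a$ in the linear system of $L|_A$. It is connected.

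Let $K_1$ be the germ at $[D]$ of the Hilbert scheme of $U$. The normal bundle sequences give
$$
h^0(N_{D/U})\le\dim K+h^0(N_{D/A})\le\dim K+h^0(L|_A)-1+h^1(\mathcal O_A).
$$
On the other hand, consider the divisors of $L\otimes\alpha$ on the nearby members $A_k$, with $\alpha\in\operatorname{Pic}^0(A_k)$ small. They form a family of distinct subvarieties of $U$ whose dimension is the number on the right. Hence $K_1$ is smooth and consists of these divisors.

Let $\mathcal M\subset X\times K_1$ be their incidence variety, near $(a,[D])$. It is Nash. The map $K_1\to K$ is a submersion and the linear systems have no base points, so $\mathcal M\to U$ is a submersion. Thus $\mathcal M$ is an incidence germ.

By very ampleness, the divisors in $A_k$ that pass through a point $x$ and are close to a given one have tangent spaces filling an open set of hyperplanes in $T_xA_k$. These hyperplanes have zero intersection, so $\mathcal M$ is nondegenerate.

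Since $\dim A\ge2$, the same hyperplanes span $T_xA_k$. A local function on $X$ that is constant along an open set of the divisors is therefore constant along an open set of the $A_k$. By bracket generation it is constant. Hence $\mathcal M$ is generically of finite type.

The formal isomorphism between $\tilde U$ and $U$ identifies the completed Douady germs of $\psi^{-1}(D)\subset\tilde U$ and $D\subset U$. We obtain an incidence germ $\tilde{\mathcal M}\subset\tilde X\times\tilde K_1$ and a formal equivalence $(\psi,g_1)$ from $\tilde{\mathcal M}$ to $\mathcal M$. By Theorem D, the series $\psi$ converges at $\psi^{-1}(a)$. ∎

## 8. Proof of Theorem C

We use Nagata's linear action [N] for nine points on a cubic, as in Steinberg [S]. The small divisors that appear are of the kind found by Arnol'd [Ar]. See [K] and [FT] for other formal principles that fail along elliptic curves in surfaces.

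### 8.1. A linear equation with only divergent solutions

Let $E=\{c=0\}$ be a smooth plane cubic, and let $p_1,\dots,p_9\in\mathbb C^3$ represent distinct points of $E$. Fix the first eight, and let $p_9$ vary continuously over a small disc $\Delta\subset E$. Put
$$
\varepsilon=\mathcal O_E(3)\Big(-\sum[p_i]\Big)\in\operatorname{Pic}^0(E).
$$
Choose a basis $g^1,\dots,g^6$ of $\{g\in\mathbb C^9:\sum g_ip_i=0\}$ that depends continuously on $p_9$. On $\mathbb C^9_a\times\mathbb C^9_b$ consider the commuting linear vector fields
$$
D_j=\sum_{i=1}^9g^j_i\,a_i\frac{\partial}{\partial b_i},\qquad j=1,\dots,6.
$$

**Lemma 8.1.1.** *For a suitable $p_9$ there is a series $\varphi\in\mathbb C[[a,b]]$ of order at least $2$ such that the $h_j=D_j\varphi$ are entire, but the system $D_j\varphi'=h_j$ has no convergent solution.*

*Proof.* Let $V_m$ be the space of polynomials that are homogeneous of degree $2m$ in each pair $(a_i,b_i)$ and of total degree $3m$ in $b$. Put $\omega=\sum(b_i/a_i)p_i$.

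An element of $V_m$ is killed by all $D_j$ exactly when it has the form $\sigma(\omega)\prod a_i^{2m}$, where $\sigma$ is a ternary form of degree $3m$. Such an expression is a polynomial exactly when $\sigma$ has multiplicity at least $m$ at every $[p_i]$. One example is $I^m$, where $I=c(\omega)\prod a_i^2$.

If $\varepsilon$ is not torsion, then $\varepsilon^m$ has no sections, so $c$ divides every such $\sigma$. By induction, the invariants in $V_m$ are then the multiples of $I^m$.

If $\varepsilon$ has order $m$, there is a second invariant, given by the classical Halphen pencil. To see this, use the sequences
$$
0\to\mathcal O((j-1)E)\to\mathcal O(jE)\to\varepsilon^j\to0
$$
on the blow-up of the nine points. They give $H^1(\mathcal O(jE))=0$ for $0\le j<m$, and then $h^0(\mathcal O(mE))=2$.

Declare the monomials orthonormal. Let $\mu_m(p_9)$ be the minimum of $\sum_j\|D_j\varphi\|$ over the unit vectors $\varphi\in V_m$ orthogonal to $I^m$. This function is continuous, and it vanishes where $\varepsilon$ has order $m$. For each $l$, the set
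$$
\bigcup_{m\ge l}\{\mu_m<m^{-2m}\}
$$
is therefore open and dense in $\Delta$. By Baire's theorem, some $p_9$ with nontorsion $\varepsilon$ lies in all these sets.

For this $p_9$ and infinitely many $m$, there are unit vectors $\varphi_m\in V_m$ orthogonal to $I^m$ with $\|D_j\varphi_m\|<m^{-2m}$. Put $\varphi=\sum m^m\varphi_m$, summed over these $m$. Since $\varphi_m$ has degree $18m$, the $D_j\varphi$ are entire.

The $D_j$ are homogeneous for the multigrading that defines $V_m$. The $V_m$-component of any formal solution $\varphi'$ therefore differs from $m^m\varphi_m$ by a multiple of $I^m$. Its norm is at least $m^m$, so $\varphi'$ diverges. ∎

### 8.2. The two neighborhoods

On $\mathbb C^{19}$, with coordinates $v=(a,b,w)$, put
$$
\tilde D_j=D_j+h_j\frac{\partial}{\partial w}.
$$
These fields commute, are complete, and vanish at $0$. Define $\tilde X$ by gluing two copies of $\mathbb C\times\mathbb C^6\times\mathbb C^{19}$ along $\xi\ne0$ by
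$$
\xi'=\frac1\xi,\qquad y'=\frac y\xi,\qquad v'=\exp\Big(\sum_j\frac{y_j^2}{\xi}\tilde D_j\Big)v. \tag{8.2.1}
$$
Define $X_0$ in the same way, with $D_j$ in place of $\tilde D_j$. Let $\tilde A\subset\tilde X$ and $A\subset X_0$ be the curves $\{y=0,\ v=0\}$.

The manifold $X_0$ is an algebraic vector bundle over the total space of $\mathcal O(1)^6\to\mathbb P^1$. It is thus rational and quasi-projective. Let $X$ be a smooth projective compactification. The normal bundle of $A$ is $\mathcal O(1)^6\oplus\mathcal O^{19}$.

Since $\tilde D_j(w-\varphi)=0$, the substitution $w\mapsto w-\varphi(a,b)$, made in both charts, is an isomorphism from the formal neighborhood of $\tilde A$ to that of $A$.

The functions $a_1,\dots,a_9,w$ are holomorphic near $A$ and have independent differentials. We finish the proof by showing that there are no ten such functions near $\tilde A$.

For small $\alpha,\beta\in\mathbb C^6$ and small $v_0$, formula (8.2.1) shows that
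$$
\xi\mapsto(\xi,\alpha,v_0)\qquad\text{and}\qquad\xi\mapsto\Big(\xi,\ \beta\xi,\ \exp\Big(-\xi\sum_j\beta_j^2\tilde D_j\Big)v_0\Big)
$$
extend to compact curves near $\tilde A$. A function $\Psi$ holomorphic near $\tilde A$ is constant on each of them.

The first curve passes through $(\xi',y',v')=(0,0,v_0)$. Hence, in the first chart, $\Psi$ is a function $\Psi_0(v)$ of $v$ alone. The second curve then gives $\tilde D_j\Psi_0=0$ for all $j$.

The linear part of $\Psi_0$ is thus killed by the $D_j$. Any eight of the $p_i$ span $\mathbb C^3$, so for each $i$ some $g^j_i$ is nonzero. It follows that the linear part involves no $b_i$.

Nor does it involve $w$. Otherwise the level set of $\Psi_0$ through $0$ would be a convergent graph $w=\varphi'(a,b)$ tangent to every $\tilde D_j$. This means that $D_j\varphi'=h_j$, contrary to Lemma 8.1.1.

At the origin of the first chart, the differentials of the functions holomorphic near $\tilde A$ therefore span a space of dimension at most nine. The germs of $\tilde A\subset\tilde X$ and $A\subset X$ are not biholomorphic. ∎
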